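# Gaussian Z-Interference Channel with a Relay Link: Exact Capacity in the Weak Interference Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the Gaussian Z-interference channel in which the interference-free receiver has a digital link to the interfered receiver. Zhou and Yu gave an achievable region for the weak interference regime and showed that its sum rate is optimal in the high signal-to-noise ratio limit. It is proved here that, for all channel parameters, their region coincides with the capacity region wherever the interfered user's rate is at least $\frac12\log_2(1+\kappa)\approx1.15$ bits. Here $\kappa\approx3.9216$ is the positive root of $(1+\kappa)\ln(1+\kappa)=2\kappa$, and no smaller constant has this property. The entire capacity region follows for an explicit range of parameters. Without the link, this range is $\mathsf{SNR}_1\ge\kappa(1+\mathsf{INR}_2)$. With a link of at least 2 bits, it includes every channel with $\mathsf{SNR}_1\ge7.6$ dB. Below the rate threshold, the capacity region is determined to within 0.13 bit. The converse rests on a new bound on the mutual information of an additive noise channel in terms of the Fisher information of the noise.

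## I. Introduction

In a Gaussian Z-interference channel, two transmitter-receiver pairs share a medium and only one receiver suffers interference. When the interference is weak, the natural strategy is that of Han and Kobayashi [2]. The interfering user superposes a common and a private Gaussian codeword, and the interfered receiver decodes the common one. Whether this strategy is optimal between the corner points of the capacity region is a long-standing question.

Zhou and Yu [1] added a noiseless link of rate $R_0$ from the interference-free receiver to the interfered receiver, which they call the Type I channel. Their Theorem 1 gives the capacity region under strong interference and an achievable region under weak interference. The latter is obtained by forwarding a bin index of the common message. Their Theorem 2 shows that its sum rate is optimal as the noise power tends to zero.

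This paper proves a matching converse at finite noise power. The converse is exact above a universal threshold on the rate of the interfered user, and this threshold is the best possible. The case $R_0=0$ is included. The exact capacity region below the threshold is not determined in general.

The main difficulty is that the interference seen by receiver 1 is a codeword plus noise, and hence is not Gaussian. User 1 might exploit this by shaping its own codebook. We limit what it can gain in terms of the Fisher information of the interference plus noise. The same quantity also controls the rate of user 2.

### A. Related Work

Without a relay link, the sum capacity in the weak interference regime follows from the work of Sato and Costa [3], [4]; see also [5]. Polyanskiy and Wu [6] established the other corner point. Etkin, Tse and Wang [7] determined the region to within half a bit per real dimension, and Gohari and Nair [8] gave improved outer bounds. Costa [9] showed that power control can enlarge the region achieved by Gaussian superposition coding.

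The closest earlier work concerns an entropy inequality conjectured by Costa, Nair, Ng and Wang [10], which would imply the optimality of Gaussian signaling. Gohari, Nair and Ng [11] proved it for large weights, which recovers a corner point. Liu [12] disproved it for some parameters and proved local optimality of Gaussians for others. He also singled out the maximization of $h(X+B)-h(B)-\frac12J(B)$ under a power constraint as a compact form of the difficulty. Theorem 3 below gives a global bound on this functional in every dimension.

The preprints [13], [14] announce general Gaussian optimality results for channels without a relay link. They have not been verified here and are not used.

For receivers joined by digital links, Wang and Tse [15] found the capacity region to within one bit per real dimension. Farsani and Khandani [16] tightened their outer bound and obtained exact results under strong and mixed interference.

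The proof borrows three known tools. These are the Fisher information inequality behind Costa's concavity of entropy power [17], the spectral calculus of Langevin diffusions [18], and the reflection coupling of Lindvall and Rogers [19]. Here the coupling is used to construct side information for receiver 1.

### B. Outline of the Paper

Section II derives the capacity results and shows that the threshold cannot be lowered. Section III proves the information inequality on which the converse depends. Section IV summarizes the results. Two technical lemmas are proved in the Appendix.

## II. Capacity Region in the Weak Interference Regime

### A. Channel Model and Notations

The channel is
$$Y_1=h_{11}X_1+h_{21}X_2+Z_1,\qquad Y_2=h_{22}X_2+Z_2,$$
where all quantities are real and $Z_1,Z_2$ are independent white Gaussian noises of power $N$. Transmitter $i$ maps an independent uniform message $M_i$ to a length-$n$ codeword, subject to an average power constraint $P_i$. Receiver 2 decodes from $Y_2^n$ and sends receiver 1 a function $V$ of $Y_2^n$ that takes at most $e^{nR_0}$ values. Receiver 1 decodes from $(Y_1^n,V)$. The capacity region $\mathcal C$ is defined with vanishing average error probability.

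Rates are in nats unless bits are specified. Put
$$\mathsf{SNR}_i=\frac{h_{ii}^2P_i}{N},\qquad \mathsf{INR}_2=\frac{h_{21}^2P_2}{N},\qquad \gamma(x)=\tfrac12\ln(1+x).$$
The weak interference regime of [1] is
$$0<\mathsf{INR}_2<\min\big\{\mathsf{SNR}_2,\ (1+\mathsf{SNR}_1)\big(e^{-2R_0}(1+\mathsf{SNR}_2)-1\big)\big\}.\tag{1}$$
For larger $\mathsf{INR}_2$, the capacity region is given in [1, Theorem 1].

For $0\le\beta\le1$, define
$$F_1(\beta)=\gamma\Big(\frac{\mathsf{SNR}_1}{1+\beta\,\mathsf{INR}_2}\Big),$$
$$F_\Sigma(\beta)=\gamma(\mathsf{SNR}_1+\mathsf{INR}_2)+\gamma(\beta\,\mathsf{SNR}_2)-\gamma(\beta\,\mathsf{INR}_2)+R_0.$$
Under (1), $F_1$ is decreasing and $F_\Sigma$ is increasing. By [1, Theorem 1], the following region of nonnegative rate pairs is achievable:
$$\mathcal R=\bigcup_{0\le\beta\le1}\Big\{R_1\le F_1(\beta),\ \ R_2\le\min\{\gamma(\mathsf{SNR}_2),\,F_\Sigma(\beta)-F_1(\beta)\}\Big\}.\tag{2}$$
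The two terms in the minimum are equal at a unique $\beta^*\in(0,1]$, which is determined by
$$e^{2R_0}(1+\mathsf{SNR}_1+\mathsf{INR}_2)(1+\beta^*\mathsf{SNR}_2)=(1+\mathsf{SNR}_2)(1+\mathsf{SNR}_1+\beta^*\mathsf{INR}_2).\tag{3}$$
In particular, $\beta^*=1$ when $R_0=0$.

The function $(1+x)\ln(1+x)/x$ increases from 1 to infinity. Let $\kappa=3.92155\ldots$ be the point where it equals 2, and define
$$\Gamma(x)=\begin{cases}\sqrt{\kappa x}/(1+\kappa),&0\le x\le\kappa,\\ \gamma(x),&x\ge\kappa.\end{cases}\tag{4}$$
The two branches have the same value and slope at $\kappa$, so $\Gamma$ is concave and strictly increasing. Differentiation shows that
$$0\le\Gamma(x)-\gamma(x)\le\Delta:=\frac1{1+\kappa}-\gamma(1/\kappa)<0.13\text{ bit}.\tag{5}$$

For a random vector $B$ with density $p$, the Fisher information is $J(B)=\mathbb E|\nabla\ln p(B)|^2$.

### B. Capacity Region

For $G\in\{\gamma,\Gamma\}$, let $\mathcal P_\beta(G)$ be the set of nonnegative pairs with
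$$R_1\le G\Big(\frac{\mathsf{SNR}_1}{1+\beta\,\mathsf{INR}_2}\Big),\qquad R_2\le\gamma(\mathsf{SNR}_2),\qquad R_1+R_2\le F_\Sigma(\beta).$$

**Theorem 1.** *In the weak interference regime (1), the following statements hold.*

*(a) $\mathcal C\subseteq\bigcup_{0\le\beta\le1}\mathcal P_\beta(\Gamma)$.*

*(b) A rate pair with $R_1\ge\gamma(\kappa)\approx1.15$ bits is achievable if and only if it belongs to $\mathcal R$.*

*(c) If*
$$\mathsf{SNR}_1\ge\kappa(1+\beta^*\mathsf{INR}_2),\tag{6}$$
*then $\mathcal C=\mathcal R$, and the sum capacity is $F_1(\beta^*)+\gamma(\mathsf{SNR}_2)$.*

*(d) If $(R_1,R_2)\in\mathcal C$, then $((R_1-\Delta)^+,R_2)\in\mathcal R$.*

*Proof.* Consider a sequence of codes with vanishing error probability. Put
$$\tilde X_1=\frac{h_{11}X_1^n}{\sqrt N},\qquad B_s=\frac{h_{21}X_2^n+\sqrt s\,Z_1^n}{\sqrt N},\qquad \alpha=\frac{\mathsf{INR}_2}{\mathsf{SNR}_2}<1.$$
Receiver 1 observes $\tilde X_1+B_1$ and $V$. The variables $M_1$, $Z_1^n$ and $(M_2,V)$ are mutually independent. Given $V$, the vector $B_s$ is therefore a finitely valued vector plus independent Gaussian noise.

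Let $j(s)$ be the average over $V$ of the conditional Fisher information of $B_s$, divided by $n$. We use the standard heat flow identities [17]
$$\frac{d}{ds}h(B_s)=\frac12J(B_s),\qquad \frac d{ds}J(B_s)=-\mathbb E\|\nabla^2\ln p_s(B_s)\|^2\le-\frac{J(B_s)^2}{n},$$
where $p_s$ is the density of $B_s$ and $\|\cdot\|$ is the Frobenius norm. Apply them conditionally on $V$. Jensen's inequality then gives $j'\le-j^2$, that is, $(1/j)'\ge1$.

Convolution does not increase Fisher information, so $j(1)\le1$. The Cramér–Rao and Jensen inequalities give $j(1)\ge1/(1+\mathsf{INR}_2)$. Hence there is a $\beta\in[0,1]$ such that
$$\frac1{j(1)}=1+\beta\,\mathsf{INR}_2,\qquad j(s)\ge\frac1{s+\beta\,\mathsf{INR}_2}\quad(\alpha\le s\le1).\tag{7}$$

Given $M_2$, the vector $B_\alpha$ has the law of a fixed multiple of $Y_2^n$. Thus $H(M_2|B_\alpha)=o(n)$ by Fano's inequality, and
$$\begin{aligned}nR_2&\le I(M_2;B_\alpha|V)+H(V)+o(n)\\
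&\le h(B_1|V)-\frac n2\int_\alpha^1j(s)\,ds-\frac n2\ln(2\pi e\alpha)+nR_0+o(n)\\
&\le h(B_1|V)-\frac n2\ln(2\pi e)+n\big[\gamma(\beta\,\mathsf{SNR}_2)-\gamma(\beta\,\mathsf{INR}_2)+R_0\big]+o(n).\end{aligned}\tag{8}$$

For user 1, Fano's inequality gives
$$nR_1\le I(\tilde X_1;\tilde X_1+B_1|V)+o(n)=h(\tilde X_1+B_1|V)-h(B_1|V)+o(n).\tag{9}$$
The first entropy is at most $\frac n2\ln\big(2\pi e(1+\mathsf{SNR}_1+\mathsf{INR}_2)\big)$. Adding (8) and (9) therefore gives $R_1+R_2\le F_\Sigma(\beta)+o(1)$.

Next, apply Theorem 3 of Section III to the mutual information in (9), for each value of $V$. By the concavity of $\Gamma$ and (7),
$$R_1\le\Gamma\big(\mathsf{SNR}_1\,j(1)\big)+o(1)=\Gamma\Big(\frac{\mathsf{SNR}_1}{1+\beta\,\mathsf{INR}_2}\Big)+o(1).$$
The bound $R_2\le\gamma(\mathsf{SNR}_2)$ is the single-user converse. Passing to a subsequence along which $\beta$ converges proves (a).

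For the other parts, note that
$$\mathcal R=\bigcup_{0\le\beta\le1}\mathcal P_\beta(\gamma).\tag{10}$$
Each rectangle in (2) lies in the corresponding $\mathcal P_\beta(\gamma)$. Conversely, take a point of $\mathcal P_\beta(\gamma)$ and increase $\beta$ until $F_1(\beta)=R_1$ or $\beta=1$. The sum-rate constraint is preserved. In either case the point lies in the rectangle indexed by the new $\beta$, because $F_\Sigma(1)-F_1(1)\ge\gamma(\mathsf{SNR}_2)$.

If a point of $\mathcal P_\beta(\Gamma)$ has $R_1\ge\gamma(\kappa)=\Gamma(\kappa)$, then the argument of $\Gamma$ is at least $\kappa$. There $\Gamma=\gamma$, so (b) follows from (a) and (10).

Under (6) we have $F_1(\beta^*)\ge\gamma(\kappa)$. Every achievable pair with $R_1<\gamma(\kappa)$ then lies in the rectangle indexed by $\beta^*$. Together with (b), this gives $\mathcal C=\mathcal R$. The monotonicity of $F_1$ and $F_\Sigma$ shows that the sum rate in (2) is largest at $\beta^*$, which proves (c).

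Finally, (d) follows from (a), (5) and (10). ∎

**Corollary 1.** *The capacity region is $\mathcal R$ in each of the following cases.*

*(i) $R_0=0$, $0<\mathsf{INR}_2<\mathsf{SNR}_2$, and $\mathsf{SNR}_1\ge\kappa(1+\mathsf{INR}_2)$.*

*(ii) Condition (1) holds, and $\kappa/\mathsf{SNR}_1+(1+\kappa)e^{-2R_0}\le1$.*

*Proof.* Case (i) is (6) with $\beta^*=1$. For (ii), put $u=1+\beta^*\mathsf{INR}_2$. Since $1+\beta^*\mathsf{SNR}_2\ge\beta^*(1+\mathsf{SNR}_2)$, equation (3) gives
$$u-1\le e^{-2R_0}(\mathsf{SNR}_1+u).$$
If (6) failed, then $\mathsf{SNR}_1<\kappa u$. Dividing the display by $u$ would give $1<\kappa/\mathsf{SNR}_1+(1+\kappa)e^{-2R_0}$, contrary to the hypothesis. ∎

### C. Numerical Examples

The inequality in Corollary 1(ii) involves neither $\mathsf{SNR}_2$ nor $\mathsf{INR}_2$. It holds, for instance, when $R_0\ge2$ bits and $\mathsf{SNR}_1\ge7.6$ dB. Combined with the strong interference results of [1], it gives the capacity region of every such channel.

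The weak interference example in [1] has $\mathsf{SNR}_1=\mathsf{SNR}_2=25$ dB, $\mathsf{INR}_2=20$ dB and $R_0=1$ bit. Here $\beta^*\approx0.1995$, and (6) reads $316\ge82.2$. The achievable region plotted in [1] is thus the capacity region, and the sum capacity is 6.159 bits.

If the link is removed, the corner points have $R_1\approx1.02$ and $R_1\approx4.15$ bits. Theorem 1(b) determines the boundary between them except where $1.02<R_1<1.15$ bits.

### D. Optimality of the Threshold

The next result shows that $\kappa$ cannot be replaced by a smaller constant in Theorem 1(b) or (c). The construction uses power control, as in [9].

**Theorem 2.** *For every $0<x<\kappa$, there is a channel satisfying (1) and $\mathsf{SNR}_1=x(1+\beta^*\mathsf{INR}_2)$ for which some achievable pair with $R_1>\gamma(x)$ lies outside $\mathcal R$.*

*Proof.* Fix $x'\in(x,\kappa)$, and put $m=(1+x')\ln(1+x')/x'<2$. Choose $u>1$ so large that $y=1/(2u-1)$ satisfies
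$$\ln(1+y)>(m-1)y.\tag{11}$$
Let $\mathsf{SNR}_1=x'u$ and $\mathsf{SNR}_2=2\,\mathsf{INR}_2$, with $\mathsf{INR}_2$ large. Choose $R_0>0$ through (3) so that $1+\beta^*\mathsf{INR}_2=x'u/x$. Then (1) holds, and $\beta=(u-1)/\mathsf{INR}_2$ is smaller than $\beta^*$.

For a fraction $\eta$ of the time, let user 1 be silent while user 2 transmits at rate $\gamma(\mathsf{SNR}_2)$. For the remaining time, use (2) with signal-to-noise ratio $\mathsf{SNR}_1/(1-\eta)$, link rate $R_0/(1-\eta)$, and splitting ratio $(w-1)/\mathsf{INR}_2$. For $(\eta,w)$ near $(0,u)$, condition (1) persists and the minimum in (2) is its second term. The resulting rates are
$$R_1=(1-\eta)\,\gamma\Big(\frac{\mathsf{SNR}_1}{(1-\eta)w}\Big),$$
$$R_1+R_2=R_0+\eta\,\gamma(\mathsf{SNR}_2)+(1-\eta)\Big[\gamma\Big(\frac{\mathsf{SNR}_1}{1-\eta}+\mathsf{INR}_2\Big)+\frac12\ln\Big(2-\frac1w\Big)\Big].$$

Choose $w=w(\eta)$ so that $R_1$ remains equal to $\gamma(x')=F_1(\beta)$. Implicit differentiation gives $w'(0)=u(1-m)$. As $\mathsf{INR}_2\to\infty$, the derivative of $R_1+R_2$ at $\eta=0$ tends to
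$$\tfrac12\big[\ln(1+y)+(1-m)y\big],$$
which is positive by (11). For large $\mathsf{INR}_2$ and small $\eta>0$, the sum rate therefore exceeds $F_\Sigma(\beta)$. On the other hand, every point of $\mathcal R$ with $R_1=F_1(\beta)$ has sum rate at most $F_\Sigma(\beta)$. ∎

## III. Mutual Information and the Fisher Information of the Noise

### A. Upper Bound

**Theorem 3.** *Let $B\in\mathbb R^n$ be the sum of a bounded random vector and an independent $\mathcal N(0,sI)$ vector, where $s>0$. Let $X$ be independent of $B$, with $\mathbb E|X-\mathbb EX|^2\le nP$, and put $j=J(B)/n$. Then*
$$I(X;X+B)\le n\,\Gamma(Pj).$$

For white Gaussian $X$ and $B$ with $Pj\ge\kappa$, the two sides are equal.

The proof constructs a pair $(S,T)$ in which both vectors have the law of $B$, and gives $T$ to a receiver that observes $X+S$. We need a lower bound on $h(S|T)$ and an upper bound on the error in estimating $S$ from $T$. Both bounds will be integrals against a single probability measure associated with $B$.

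The following lemma supplies the entropy bound. It is a variational form of de Bruijn's identity and is proved in Appendix A.

**Lemma 1.** *Let $d\Xi_t=\mu(\Xi_t)\,dt+A\,dW_t$, where $A$ is a constant matrix, $W$ is a standard Brownian motion independent of $\Xi_0$, and $\mu$ is smooth with bounded first and second derivatives. Suppose that $\Xi_0$ has finite second moment and finite differential entropy. Let the vector field $\theta_t(x)$ and its spatial derivatives of first order be bounded and uniformly continuous in $(t,x)$. Then*
$$h(\Xi_\tau)-h(\Xi_0)\ge\int_0^\tau\mathbb E\Big[\operatorname{div}\mu+\operatorname{div}(A\theta_t)-\tfrac12|\theta_t|^2\Big](\Xi_t)\,dt.$$

### B. Spectral Measure of the Noise

Let $p$ be the density of $B$, and put $\rho=\nabla\ln p$. The function $s\rho(x)+x$ is the posterior mean of the bounded summand of $B$. Hence all derivatives of $\rho$ of order at least one are bounded.

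We use the following standard facts [18]. The operator $L=\nabla^2+\rho\cdot\nabla$, where $\nabla^2$ here denotes the Laplacian, is self-adjoint on $L^2(p)$. Its kernel consists of the constants. The quadratic form of $-L$ is $\mathbb E|\nabla\varphi(B)|^2$, with domain $H^1(p)$, and smooth compactly supported functions are dense in that domain. The diffusion
$$dG_t=\tfrac12\rho(G_t)\,dt+dW_t,\qquad G_0\sim p,\tag{12}$$
is stationary and has semigroup $e^{tL/2}$.

Put $z(x)=x-\mathbb EB$, and let $E_\xi$ be the spectral resolution of $-L$. Define a measure on $(0,\infty)$ and a family of vector fields by
$$\sigma(d\xi)=\frac\xi n\sum_{i=1}^nd\langle z_i,E_\xi z_i\rangle,\qquad \varphi_f=f(-L)z.$$
Thus $\varphi_1=z$ and $\varphi_\xi=-\rho$. Since $\nabla z=I$, the spectral theorem gives
$$\begin{gathered}\mathbb E\,\varphi_f\cdot\varphi_g=n\!\int\frac{fg}{\xi}\,d\sigma,\qquad
\mathbb E\langle\nabla\varphi_f,\nabla\varphi_g\rangle=n\!\int fg\,d\sigma,\\
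\mathbb E\operatorname{div}\varphi_f=n\!\int f\,d\sigma.\end{gathered}\tag{13}$$
Here the fields are evaluated at $B$, and the matrix inner product is the Frobenius one. In particular, $\sigma$ is a probability measure and
$$\int\xi\,d\sigma=j.\tag{14}$$

The integrals of $1/\xi$ and $\xi^2$ are finite, because $z\in L^2(p)$ and $\nabla\rho$ is bounded. Consequently $\varphi_f\in H^1(p)$ whenever $|f(\xi)|\le C(1+\xi)$. All functions used below satisfy such a bound.

Itô's formula, extended by density, gives
$$\varphi_f(G_t)=\varphi_{fe^{-\xi t/2}}(G_0)+\int_0^t\nabla\varphi_{fe^{-\xi(t-r)/2}}(G_r)\,dW_r.\tag{15}$$

We will apply Lemma 1 to pairs with both marginals equal to $p$, using fields $\theta_t(x,y)=\varphi_{f_t}(x)-\varphi_{g_t}(y)$. The two terms will be continuous in $t$ as elements of $H^1(p)$. The right side of Lemma 1 is continuous in these $H^1(p)$ norms. Approximation by smooth compactly supported fields, uniformly in $t$, therefore justifies this use.

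### C. Construction of the Side Information

Put $D=1+\kappa$, so that $\ln D=2-2/D$. Define $b<b'$ by
$$e^{-b}+e^{-b'}=1,\qquad b+b'=D/2.$$
Numerically, $b\approx0.09899$ and $b'\approx2.36178$.

The construction has two stages. First run (12) for time $a=2(b'-b)$, and set $(S_0,T_0)=(G_a,G_0)$. Then, with a fresh Brownian motion $W$, run
$$dS_t=\tfrac12\rho(S_t)\,dt+dW_t,\qquad dT_t=\tfrac12\rho(T_t)\,dt-dW_t\qquad(0\le t\le b).\tag{16}$$
Both marginals remain equal to $p$. Set $(S,T)=(S_b,T_b)$, and define
$$c_t(\xi)=(1+e^{-\xi a/2})e^{-\xi t}-1,$$
$$c(\xi)=c_b(\xi)=e^{-b\xi}+e^{-b'\xi}-1,\qquad v(\xi)=\frac{1-c(\xi)^2}{\xi}.\tag{17}$$

To see why these times are chosen, suppose that $B$ is white Gaussian with variance $1/\xi$. Then $c(\xi)$ is the correlation coefficient of $S$ and $T$, and $v(\xi)$ is the conditional variance of $S$ given $T$. The choice of $a$ and $b$ makes $c(1)=0$ and $v(0^+)=D$. Without the second stage, the correlation would never vanish.

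**Lemma 2.** *For $0<r\le b$, put*
$$m_r=1-e^{-r/2},\qquad \zeta_r(\xi)=e^{-\xi r/2}-e^{-r/2}-m_r\,c(\xi)\,e^{-\xi r/2},$$
*and let $\omega(\xi)=\int_0^b\zeta_r(\xi)^2/m_r\,dr$. With $\hat S=\mathbb EB+\varphi_c(T)$, we have*
$$h(S|T)\ge\frac n2\int\ln(2\pi e\,v)\,d\sigma,\tag{18}$$
$$\mathbb E|S-\hat S|^2\le n\int(v+\omega)\,d\sigma.\tag{19}$$

*Proof.* Consider the first stage, and put $v_t(\xi)=(1-e^{-\xi t})/\xi$.

We begin with a bound at a small time $\epsilon$. By Girsanov's theorem, the average relative entropy of the law of $G_\epsilon$ given $G_0$, with respect to $\mathcal N(G_0,\epsilon I)$, is at most $\epsilon nj/8$. By (13) and (15),
$$\mathbb E|G_\epsilon-G_0|^2=2n\int\frac{1-e^{-\xi\epsilon/2}}{\xi}\,d\sigma\ge n\epsilon-\frac{n\epsilon^2j}{4}.$$
These two estimates give
$$h(G_\epsilon|G_0)\ge\frac n2\ln(2\pi e\epsilon)-\frac{nj\epsilon}{4}.\tag{20}$$

Apply Lemma 1 to $(G_t,G_0)$ on $[\epsilon,a]$, with $A=(I,0)^{\mathsf T}$, $f=1/v_t$, and
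$$\theta_t(x,y)=\varphi_f(x)-\varphi_{fe^{-\xi t/2}}(y).$$
By (13) and (15), $\mathbb E|\theta_t|^2=n\int f^2v_t\,d\sigma=n\int f\,d\sigma$. The integrand in Lemma 1 is therefore
$$\frac n2\int\Big(\frac1{v_t}-\xi\Big)d\sigma=\frac n2\int\partial_t\ln v_t\,d\sigma.$$
Integrate in $t$, use (20) and $v_\epsilon\le\epsilon$, and let $\epsilon\to0$. Since $v_a=(1-c_0^2)/\xi$, this yields
$$h(S_0|T_0)\ge\frac n2\int\ln\frac{2\pi e(1-c_0^2)}{\xi}\,d\sigma.\tag{21}$$

Now consider the second stage. Apply (15) to both processes in (16). The Itô isometry gives
$$\begin{aligned}\mathbb E\,\varphi_f(S_t)\cdot\varphi_g(T_t)={}&n\int\frac{fg}{\xi}\,e^{-\xi t}c_0\,d\sigma\\
&-\int_0^t\mathbb E\big\langle\nabla\varphi_{fe^{-\xi r/2}}(S_{t-r}),\nabla\varphi_{ge^{-\xi r/2}}(T_{t-r})\big\rangle\,dr.\end{aligned}\tag{22}$$
If the last expectation were replaced by $n\int fge^{-\xi r}d\sigma$, the right side would equal $n\int fgc_t/\xi\,d\sigma$. When $f=g$, the Cauchy–Schwarz inequality and (13) show that the expectation is at most this replacement. Hence
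$$\mathbb E|\varphi_f(S_t)-\varphi_f(T_t)|^2\le2n\int\frac{f^2(1-c_t)}{\xi}\,d\sigma.\tag{23}$$

Apply Lemma 1 to $(S_t,T_t)$, with $A=(I,-I)^{\mathsf T}$, $f=\xi/(1-c_t)$, and $\theta_t(x,y)=\varphi_f(x)-\varphi_f(y)$. By (13) and (23), the integrand is at least
$$n\int\Big(-\xi+2f-\frac{f^2(1-c_t)}\xi\Big)d\sigma=n\int\frac{\xi c_t}{1-c_t}\,d\sigma=\frac n2\int\partial_t\ln(1-c_t^2)\,d\sigma.$$
The last equality uses $\partial_tc_t=-\xi(1+c_t)$. The entropy $h(T_t)$ is constant, so integrating and adding (21) proves (18).

It remains to prove (19). Fix $r$, and abbreviate
$$m=m_r,\qquad f=e^{-\xi r/2},\qquad g=ce^{-\xi r/2},\qquad y=f-(1-m).$$
Then $\nabla\varphi_f=(1-m)I+\nabla\varphi_y$ and $y-mg=\zeta_r$. For any pair $(S',T')$ with marginals $p$, (13) and the arithmetic-geometric mean inequality give
$$\begin{aligned}\mathbb E\langle\nabla\varphi_f(S'),\nabla\varphi_g(T')\rangle&\le n\int\Big((1-m)g+\frac{y^2}{2m}+\frac{mg^2}2\Big)d\sigma\\&=n\int\Big(fg+\frac{\zeta_r^2}{2m}\Big)d\sigma.\end{aligned}$$
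Substituting this into (22) at $t=b$ gives
$$\mathbb E\,\varphi_1(S)\cdot\varphi_c(T)\ge n\int\Big(\frac{c^2}\xi-\frac\omega2\Big)d\sigma.$$
Expanding $\mathbb E|\varphi_1(S)-\varphi_c(T)|^2$ by (13) now proves (19). ∎

### D. Proof of Theorem 3

The last ingredient is an inequality in one real variable, proved in Appendix B.

**Lemma 3.** *For all $\xi>0$ and $d\ge D$,*
$$\xi-1+\ln v(\xi)\ge\frac{\xi-2+v(\xi)+\omega(\xi)}{d}.$$

Take $X$ independent of $(S,T)$. By data processing,
$$h(X+S)=I(T;X+S)+h(X+S|T)\le I(T;S)+h(X+S-\hat S).$$
Subtract $h(S)$, and bound the last entropy by comparison with a white Gaussian of variance $d$. This gives
$$I(X;X+B)\le\frac n2\ln(2\pi d)+\frac{nP+\mathbb E|S-\hat S|^2}{2d}-h(S|T).$$
For $d\ge D$, Lemma 2, Lemma 3 and (14) then give
$$\begin{aligned}\frac2nI(X;X+B)&\le\ln d-1+\frac Pd+\int\Big(\frac{v+\omega}d-\ln v\Big)d\sigma\\
&\le\ln d-2+\frac{2+P}d+\Big(1-\frac1d\Big)j.\end{aligned}\tag{24}$$

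Scaling $X$ and $B$ by a common factor preserves the hypotheses, the mutual information, and the product $Pj$.

If $Pj\ge\kappa$, scale so that $j=1$ and take $d=1+P\ge D$. The right side of (24) becomes $\ln(1+P)$.

If $0<Pj<\kappa$, scale so that $P=\kappa j$ and take $d=D$. The right side becomes $(P+\kappa j)/D=2\sqrt{\kappa Pj}/D$.

In both cases the bound is $2\Gamma(Pj)$. The case $P=0$ is immediate. ∎

## IV. Summary

For the Gaussian Z-interference channel with a digital link to the interfered receiver, Gaussian superposition coding with decode-and-forward relaying is exactly optimal whenever the interfered user's rate is at least $\gamma(\kappa)\approx1.15$ bits. This gives the whole capacity region and the exact sum capacity under (6), including for channels without a relay link.

The threshold cannot be lowered, since below it power control does strictly better on some channels. When (6) fails, the part of the capacity region below the threshold is determined here only to within 0.13 bit. Whether Gaussian codebooks with power control achieve that part is left open.

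## Appendix

### A. Proof of Lemma 1

Split $[0,\tau]$ into steps of length $\delta$. In each step, first apply the map $x\mapsto x+\delta\mu(x)$, and then add $A$ times the Brownian increment.

For small $\delta$, the map is a diffeomorphism. It changes the entropy by
$$\mathbb E\ln\det(I+\delta\nabla\mu)=\delta\,\mathbb E\operatorname{div}\mu+O(\delta^2),$$
where the error term is uniform over the input law.

While the noise is being added, de Bruijn's identity shows that the entropy grows at rate $\frac12\mathbb E|A^{\mathsf T}\nabla\ln q|^2$, where $q$ is the current density. If $A$ is not surjective, apply this identity conditionally on the component orthogonal to its range. Completing the square and integrating by parts give
$$\tfrac12\mathbb E|A^{\mathsf T}\nabla\ln q|^2\ge\mathbb E\big[-\theta\cdot A^{\mathsf T}\nabla\ln q-\tfrac12|\theta|^2\big]=\mathbb E\big[\operatorname{div}(A\theta)-\tfrac12|\theta|^2\big].$$

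Sum these bounds over the steps. Since $\mu$ is Lipschitz, the scheme converges to $\Xi$ in mean square, uniformly on $[0,\tau]$. The sum therefore converges to the stated integral.

Finally, differential entropy is upper semicontinuous under mean-square convergence. Indeed, up to a constant it equals half the second moment minus the relative entropy with respect to a standard Gaussian, and relative entropy is lower semicontinuous. The inequality thus passes to the limit. ∎

### B. Proof of Lemma 3

The function $c$ is convex and decreasing, with $c(0)=1$, $c(1)=0$ and $c>-1$. Hence
$$q(\xi)=\frac{c(\xi)}{1-\xi},\qquad q(1)=-c'(1),$$
is decreasing and takes values in $(0,1]$. It follows that
$$\xi-2+v=\frac{(\xi-1)^2-c^2}{\xi}\ge0.$$
Since $\omega\ge0$, it suffices to treat $d=D$. We must show that
$$\Lambda(\xi):=\xi-1+\ln v-\frac{\xi-2+v+\omega}{D}\ge0.$$

**Bounds on $\omega$.** The two terms $e^{-\xi r/2}-e^{-r/2}$ and $m_rce^{-\xi r/2}$ both have the sign of $1-\xi$. Each has magnitude at most 1. By convexity, each also has magnitude at most $m_r|1-\xi|$. Their difference $\zeta_r$ therefore obeys both bounds.

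For $\xi\le1$, we can also write
$$\zeta_r=m_r(1-ce^{-\xi r/2})-(1-e^{-\xi r/2}).$$
Both terms lie in $[0,3m_r\xi]$, because $1-c\le\xi D/2$, $r<0.1$ and $r/2\le2m_r$.

Since $\int_0^bm_r\,dr\le b^2/4<0.0025$, we obtain
$$\omega\le0.0025(\xi-1)^2,\qquad \omega\le b|\xi-1|,\qquad \omega\le0.0225\,\xi^2\ \ (\xi\le1).\tag{25}$$

**The range $0<\xi\le1/3$.** Put $y=\ln(D/v)$. Using $\ln D=2-2/D$,
$$\Lambda=(1-1/D)\xi-(y-1+e^{-y})-\omega/D.$$
We have
$$\frac vD=\frac{e^{-b\xi}+e^{-b'\xi}}2\cdot\frac{(1-e^{-b\xi})+(1-e^{-b'\xi})}{(b+b')\xi}\le1.$$
The first factor is at least $e^{-D\xi/4}$. By $(1-e^{-x})/x\ge e^{-x/2}$ and Jensen's inequality, the second is at least $e^{-(b^2+b'^2)\xi/D}$. Therefore $0\le y\le2.37\xi$.

The function $y-1+e^{-y}$ is convex and increasing for $y\ge0$, and it vanishes at zero. Hence
$$y-1+e^{-y}\le3\xi\,(0.79-1+e^{-0.79})<0.74\,\xi.$$
Also $\omega/D<0.01\xi$ and $1-1/D>0.79$. Thus $\Lambda>0$ on this range.

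**The range $1/3\le\xi\le3$.** At $\xi=1$ we have $\Lambda=0$. Put
$$u(\xi)=\frac{\xi-1-\ln\xi}{(\xi-1)^2}=\int_0^1\frac{1-t}{(1+t(\xi-1))^2}\,dt,$$
which is decreasing. For $\xi\ne1$, the inequality $-\ln(1-c^2)\le c^2/(1-c^2)$ and (25) give
$$\frac{\Lambda}{(\xi-1)^2}\ge u(\xi)-\Big[\frac{1-q^2}{D\xi}+\frac{q^2}{1-c^2}\Big]-0.001.$$

The bracket increases with $q^2$, because $D\xi>1$. On an interval $[\xi_0,\xi_1]$, it is therefore at most
$$w=\frac{1-\bar q^2}{D\xi_0}+\frac{\bar q^2}{1-\bar c^2}$$
for any $\bar q\in[q(\xi_0),1]$ and any $\bar c<1$ with $\bar c\ge\max\{|c(\xi_0)|,|c(\xi_1)|\}$. Evaluating (17) at the endpoints gives the following bounds.

| $[\xi_0,\xi_1]$ | $\bar q$ | $\bar c$ | $w\le$ | $u(\xi_1)\ge$ |
|---|---|---|---|---|
| $[1/3,\,0.4]$ | 0.635 | 0.423 | 0.856 | 0.878 |
| $[0.4,\,0.5]$ | 0.584 | 0.351 | 0.725 | 0.772 |
| $[0.5,\,0.7]$ | 0.518 | 0.259 | 0.586 | 0.629 |
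| $[0.7,\,1]$ | 0.416 | 0.125 | 0.417 | 0.500 |
| $[1,\,2]$ | 0.313 | 0.171 | 0.285 | 0.306 |
| $[2,\,3]$ | 0.171 | 0.257 | 0.131 | 0.225 |

In every row $u(\xi_1)-w>0.02$, so $\Lambda\ge0$ on this range.

**The range $\xi\ge3$.** Here $c<0$, so $1-c^2\ge1+c\ge e^{-b\xi}$. Also $v\le1/3$. By (25),
$$\Lambda\ge\xi-1-b\xi-\ln\xi-\frac{\xi-5/3+b(\xi-1)}D.$$
The right side exceeds 0.29 at $\xi=3$. Its derivative is at least $1-b-\frac13-(1+b)/D>0$. This completes the proof. ∎
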